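# Information bounds for binary panel data with application to probit and generalized logit models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the binary choice model with fixed effects, the slope can be estimated with parametric rate if the errors are logistic. For two periods, Chamberlain showed that no other error distribution allows this. For longer panels some further examples are known, and it has been open which distributions can occur. We answer this question by analysing the range of the adjoint score operator. Every analytic error distribution function $F$ has a threshold $\tau(F)$. For continuous covariates, the information is zero with fewer than $\tau(F)$ periods, while a regular $\sqrt n$-consistent estimator exists with $2\tau(F)$ periods. The threshold is finite if and only if $F$ is a rational function on a commutative algebraic group, restricted to a one-parameter subgroup. For non-oscillating $F$ this means that $F$ is a quotient of exponential polynomials. Probit, complementary log-log and Student errors are excluded for every panel length, whereas all finite logistic location mixtures are admissible. The classification extends to infinitely differentiable $F$.

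## 1 Introduction

Fixed effects are the standard device for handling unobserved heterogeneity in panel data. In the binary choice model we observe $n$ independent copies of $(X,Y)$, where for a fixed number $T$ of periods

$$Y_t=\mathbb 1\{\varepsilon_t\le X_t^\top\beta+\alpha\},\qquad t=1,\dots,T. \tag{1.1}$$

The errors $\varepsilon_t$ are i.i.d. with known distribution function $F$ and independent of $(X,\alpha)$. The conditional law of $\alpha$ given $X$ is unrestricted. It reaches the data only through an integral operator, so the slope $\beta\in\mathbb R^k$ is a derived parameter in an inverse problem. Whether it can be estimated with rate $n^{-1/2}$ depends on $F$ in a delicate way.

For logistic $F$, conditioning on $\sum_tY_t$ removes $\alpha$, see Rasch [15] and Andersen [2]. Chamberlain [6] proved the converse for $T=2$. Unless $F$ is logistic, the information for $\beta$ is zero, and with bounded covariates identification fails on an open set of parameters. Davezies, D'Haultfœuille and Mugnier [8] showed that this does not carry over to $T\ge3$, see also Johnson [11]. Their examples are the generalized logistic distributions, for which $F/(1-F)$ or its reciprocal is a combination of $T-1$ exponentials. They left open whether there are others.

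Bonhomme [3] reduced the search for valid moment conditions to a projection problem. Dhaene and Weidner [9] studied this problem numerically for the probit model and constructed approximately valid conditions. To our knowledge, the admissible error distributions have not been characterized beyond two periods. Our aim is to find all smooth $F$ for which some finite number of periods suffices.

We follow the approach of Trabs [16], which builds on van der Vaart [17]. One linearizes the inverse problem by its score operator and decides regular estimability from the range of the adjoint, exploiting its convolution structure. In model (1.1) the range condition becomes a functional equation: the translates of $F$ must satisfy a polynomial relation of degree at most one in each of them. We show that such a relation forces a rational addition law. The passage from addition laws to algebraic groups is classical, see Painlevé [14] and Abe [1], and we carry it out with Weil's theorem [18]. Conversely, a dimension count produces relations for every function that arises in this way. A scaling argument shows that they always carry information on $\beta$.

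The resulting class is much larger than the generalized logistic family, and new examples appear already for $T=3$. We obtain bounds on the minimal number of periods, but we do not list the distributions belonging to each value of it.

Section 2 derives the information bound, and Section 3 treats the case of zero information, including the probit model. Section 4 contains the estimator and the classification. Section 5 removes the assumption of analyticity. The longer proofs are collected in Section 6.

## 2 The panel model as an indirect model

### 2.1 Setting and moment functions

We regard $X$ as a $T\times k$ matrix with rows $X_t^\top$ and keep its law fixed. For $u\in\mathbb R^T$ let $p(u)\in\mathbb R^{2^T}$ have the coordinates

$$p_y(u)=\prod_{t=1}^TF(u_t)^{y_t}(1-F(u_t))^{1-y_t},\qquad y\in\{0,1\}^T.$$

A scalar added to a vector is added to each coordinate. If $\pi(d\alpha|x)$ is the conditional law of the fixed effect, the probability vector of $Y$ given $X=x$ is

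$$q_{\beta,\pi}(x)=\int p(x\beta+\alpha)\,\pi(d\alpha|x).$$

The law of $(X,Y)$ is denoted by $P_{\beta,\pi}$. At the true parameter $(\beta_0,\pi_0)$ we write $q$ and $P_0$.

**Assumption A.**

1. $F$ is real analytic on $\mathbb R$ and $F'$ is bounded.
2. $X$ is bounded.
3. There are a compact interval $J$ of positive length and $c_0>0$ such that $\pi_0(d\alpha|x)\ge c_0\mathbb 1_J(\alpha)\,d\alpha$ for all $x$.

Then $F$ is strictly increasing, and the coordinates of $q(X)$ are bounded away from zero. For $a\in\mathbb R^T$ define

$$V(a)=\operatorname{lin}\{p(a+\alpha):\alpha\in\mathbb R\},\qquad \mathcal N(a)=V(a)^\perp,$$

and let $\Pi(a)$ be the orthogonal projection onto $\mathcal N(a)$. These objects do not change if a scalar is added to $a$. The elements of $\mathcal N(a)$ are the moment functions of [3].

The linear forms $m^\top p(u)$ correspond bijectively to the polynomials in $F(u_1),\dots,F(u_T)$ of degree at most one in each variable. Writing $F_s=F(\cdot+s)$, we thus have $\mathcal N(a)\ne\{0\}$ if and only if the $2^T$ functions

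$$\varphi_S=\prod_{t\in S}F_{a_t},\qquad S\subseteq\{1,\dots,T\}, \tag{2.1}$$

are linearly dependent.

**Definition 2.1.** The *threshold* $\tau(F)$ is the smallest $T$ such that $\mathcal N(a)\ne\{0\}$ for all $a\in\mathbb R^T$. If there is no such $T$, we put $\tau(F)=\infty$.

Clearly $\tau(F)\ge2$, and linear dependence persists when periods are added. For analytic $F$ the Gram matrix

$$\Gamma(a)=\int_Jp(a+\alpha)p(a+\alpha)^\top d\alpha$$

is analytic in $a$ and has kernel $\mathcal N(a)$.

**Lemma 2.2.** *Let $F$ be analytic.*

*(i) If $T<\tau(F)$, then $\mathcal D_T:=\{a:\mathcal N(a)\ne\{0\}\}$ is a closed Lebesgue null set.*

*(ii) If $T\ge\tau(F)$, the set $\mathcal R$ on which $\dim V(a)$ is maximal is open and has full measure. There is an analytic matrix function $M(a)=\rho(a)\Pi(a)$, where the scalar $\rho$ is nonzero exactly on $\mathcal R$, such that $M(a+s)=M(a)$ for all $s\in\mathbb R$.*

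*Proof.* In (i), $\mathcal D_T$ is the zero set of the nonzero analytic function $\det\Gamma$.

For (ii) let $r$ be the maximal rank of $\Gamma$ and write $\det(\lambda-\Gamma(a))=\lambda^{2^T-r}\chi_a(\lambda)$. The polynomial $\chi_a$ has analytic coefficients and vanishes at all nonzero eigenvalues. Hence $\chi_a(\Gamma(a))=\chi_a(0)\Pi(a)$, and $\chi_a(0)\neq0$ exactly on $\mathcal R$. We obtain $M(a)$ by evaluating this matrix at $a-a_1$. ∎

In particular, $\ker M(a)=V(a)$ for $a\in\mathcal R$.

### 2.2 Score operator and information bound

We use the following form of the convolution theorem [16, Thm. 2.7, Cor. 2.14]. Suppose an i.i.d. model is Hellinger differentiable along a linear space of paths, with continuous score operator $A$. Let a real parameter have gradient $\tilde\chi$. If $\tilde\chi\in\operatorname{ran}A^\star$, the limit law of every regular estimator has the convolution factor $N(0,\|(A^\star)^\dagger\tilde\chi\|^2)$, where $\dagger$ is the Moore–Penrose inverse. Otherwise no regular estimator exists [17].

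Our paths are $t\mapsto(\beta_0+tv,(1+tb)\pi_0)$. Here $v\in\mathbb R^k$, and $b(\alpha,x)$ is bounded with $\int b(\alpha,x)\pi_0(d\alpha|x)=0$. We measure $b$ in the $L^2$-norm of the law of $(\alpha,X)$. A function of $(x,y)$ is identified with a function $\psi(x)\in\mathbb R^{2^T}$.

Let $\dot q(x)$ be the Jacobian of $\beta\mapsto q_{\beta,\pi_0}(x)$ at $\beta_0$. Along each path the conditional probabilities are bounded away from zero and have bounded continuous derivatives. Dominated convergence gives Hellinger differentiability with the continuous score operator

$$A(v,b)(x)=\operatorname{diag}(q(x))^{-1}\Big(\dot q(x)v+\int p(x\beta_0+\alpha)\,b(\alpha,x)\,\pi_0(d\alpha|x)\Big).$$

By Fubini's theorem its adjoint is

$$A^\star\psi=\Big(\mathbb E[\dot q(X)^\top\psi(X)],\ \ (\alpha,x)\mapsto\psi(x)^\top\big(p(x\beta_0+\alpha)-q(x)\big)\Big). \tag{2.2}$$

The parameter $c^\top\beta$ has gradient $(c,0)$. Put

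$$\Omega(x)=\Pi(x\beta_0)\operatorname{diag}(q(x))\Pi(x\beta_0),\qquad I=\mathbb E\big[\dot q(X)^\top\Omega(X)^\dagger\dot q(X)\big].$$

The next result is in substance contained in [3].

**Proposition 2.3.** *Under Assumption A, $(c,0)\in\operatorname{ran}A^\star$ if and only if $c\in\operatorname{ran}I$. In this case the information bound for $c^\top\beta$ is $c^\top I^\dagger c$. Moreover, $v^\top Iv=0$ if and only if $\dot q(X)v\in V(X\beta_0)$ almost surely.*

*Proof.* By analyticity and A(3), the second component in (2.2) vanishes if and only if $\psi(x)-(\psi(x)^\top q(x))\mathbf 1\in\mathcal N(x\beta_0)$ for almost all $x$. Functions of $x$ alone are annihilated by $A^\star$. They are also orthogonal in $L^2(P_0)$ to all functions with values in $\mathcal N(x\beta_0)$. So it suffices to consider $\psi$ with $\psi(x)\in\mathcal N(x\beta_0)$.

For such $\psi$ the first component is $(\langle\ell_j,\psi\rangle_{P_0})_{j\le k}$, where $\ell_1,\dots,\ell_k$ are the columns of $\Omega^\dagger\dot q$. Their Gram matrix is $I$. Hence $A^\star\psi=(c,0)$ is solvable exactly for $c\in\operatorname{ran}I$, and the solution of minimal norm is $\Omega^\dagger\dot qI^\dagger c$. The last claim follows from $\ker\Omega(x)^\dagger=V(x\beta_0)$. ∎

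## 3 Short panels and the probit model

Where $\Gamma$ is invertible, a change of $\beta$ can be absorbed by the fixed effects. This is the mechanism of [6], which we need in quantitative form. The following lemma does not require analyticity.

**Lemma 3.1.** *Let $F$ be Lipschitz with values in $(0,1)$, and let A(2) and A(3) hold. There is $L>0$ such that for every $\beta$ with $t:=|\beta-\beta_0|\in(0,1]$ some kernel $\pi\ge\pi_0/2$ satisfies*

$$\chi^2(P_{\beta,\pi},P_0)\le Lt^2\,P_0\big(\det\Gamma(X\beta_0)<Lt\big).$$

*Proof.* Uniformly on the range of $X$, both $|q-q_{\beta,\pi_0}|$ and $|\det\Gamma(x\beta)-\det\Gamma(x\beta_0)|$ are at most $Ct$, and the adjugate of $\Gamma(x\beta)$ has norm at most $C$. Let $L\ge2C$. On $E=\{x:\det\Gamma(x\beta_0)\ge Lt\}$ we get $\|\Gamma(x\beta)^{-1}\|\le2C/(Lt)$. Define

$$h(\alpha,x)=\mathbb 1_E(x)\,\mathbb 1_J(\alpha)\,p(x\beta+\alpha)^\top\Gamma(x\beta)^{-1}\big(q(x)-q_{\beta,\pi_0}(x)\big).$$

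Then $|h|\le2C^2/L\le c_0/2$ for large $L$. On $E$ we have $\int p(x\beta+\alpha)h(\alpha,x)\,d\alpha=q(x)-q_{\beta,\pi_0}(x)$, and summing the coordinates shows $\int h\,d\alpha=0$.

Thus $\pi=\pi_0+h\,d\alpha$ is a probability kernel, and $q_{\beta,\pi}=q$ on $E$. Outside $E$ the conditional $\chi^2$-distance is $O(t^2)$, because $q$ is bounded from below. ∎

**Theorem 3.2.** *Grant Assumption A and let $T<\tau(F)$.*

*(i) If $P_0(X\beta_0\in\mathcal D_T)=0$, then $I=0$. No functional $c^\top\beta$ with $c\neq0$ has a regular estimator.*

*(ii) If the support of $X\beta_0$ does not meet $\mathcal D_T$, then every $\beta$ near $\beta_0$ satisfies $P_{\beta,\pi}=P_0$ for some $\pi$.*

*(iii) If $X$ has a bounded Lebesgue density and $\beta_0\ne0$, there are $\kappa,\epsilon>0$ such that, with $r_n=\epsilon n^{-1/(2+\kappa)}$ and for every unit vector $c$,*

$$\liminf_{n\to\infty}\ \inf_{\hat\theta_n}\ \sup_{|\beta-\beta_0|\le2r_n,\ \pi\ge\pi_0/2}P_{\beta,\pi}^{\otimes n}\big(|\hat\theta_n-c^\top\beta|\ge r_n\big)\ge\tfrac14 .$$

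*Proof.* Part (i) follows from Proposition 2.3. In (ii), $\det\Gamma(X\beta_0)$ is bounded from below, so the bound in Lemma 3.1 vanishes for small $t$.

In (iii), the function $x\mapsto\det\Gamma(x\beta_0)$ is analytic and nonzero. Near each point, some directional derivative of some order $j$ is therefore bounded away from zero. For $j\geq1$, the sublevel set at height $\eta$ then has length $O(\eta^{1/j})$ on each line in that direction [5]. By compactness, $P_0(\det\Gamma(X\beta_0)<\eta)\le C\eta^\kappa$ for some $\kappa>0$.

For $\beta=\beta_0+2r_nc$, Lemma 3.1 gives $n\chi^2\le C'\epsilon^{2+\kappa}$. For small $\epsilon$ the two product measures are within $1/2$ in total variation, and Le Cam's two-point argument applies. ∎

The set $\mathcal D_T$ contains all points with two equal coordinates. Designs that reach such points may identify the direction of $\beta$, as in Manski [13]. By (iii), they still do not give the parametric rate.

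For light tails, an elementary comparison determines the threshold.

**Proposition 3.3.** *If $F>0$ and $F(u-1)/F(u)\to0$ as $u\to-\infty$, then $\tau(F)=\infty$. The same holds under the analogous condition on the right tail.*

*Proof.* We construct by induction on $T$ a vector $a\in\mathbb Z^T$ and a sequence $u_j\to-\infty$ such that $|\log(\varphi_S/\varphi_{S'})(u_j)|\to\infty$ for all $S\ne S'$. Along a subsequence the $\varphi_S$ are then totally ordered by asymptotic domination, so they are linearly independent.

The case $T=0$ is trivial. Given $a$ and $(u_j)$, take $4^T+1$ integers $s$ as candidates for $a_{T+1}$. Pass to a subsequence along which all the quantities $\log(F_s\varphi_S/\varphi_{S'})(u_j)$ converge in $[-\infty,\infty]$. Since $|\log(F_s/F_{s'})(u_j)|\to\infty$ for $s\ne s'$, each of the $4^T$ pairs $(S,S')$ gives a finite limit for at most one candidate. Some candidate remains, and it completes the induction.

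For the right tail, note that $1-F(-\cdot)$ has the same threshold as $F$. ∎

**Example 3.4 (Probit and complementary log-log).** Normal and extreme value errors satisfy the tail condition, so Theorem 3.2 applies for every $T$. For normal errors,

$$\log\varphi_S(u)=-|S|u^2/2-u\sum_{t\in S}a_t+O(\log|u|)\qquad\text{as }u\to-\infty.$$

Hence $a\in\mathcal D_T$ is possible only if two different index sets of equal size have the same sum $\sum_{t\in S} a_t$.

## 4 Models with positive information

### 4.1 Identification and regularity

Moment functions are useful only if they vary with $\beta$. This turns out to be automatic, even for the scale of $\beta$.

**Lemma 4.1.** *Let $F$ be analytic, $T=\tau(F)<\infty$ and $\beta_0\ne0$. For $\beta\notin\{0,\beta_0,-\beta_0\}$ and $v\ne0$, neither of the functions*

$$M(x\beta)\,p(x\beta_0+\alpha)\qquad\text{and}\qquad M(x\beta_0)\,\partial_t\big|_{t=0}\,p(x(\beta_0+tv)+\alpha)$$

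*vanishes identically in $(x,\alpha)\in\mathbb R^{T\times k}\times\mathbb R$.*

The proof is given in Section 6.1. We must also exclude cancellation when $\alpha$ is integrated out.

**Assumption B.** We have $\beta_0\ne0$, and $X$ has a Lebesgue density which is positive on $\mathcal X^T$ for some nonempty open set $\mathcal X\subseteq\mathbb R^k$. In addition, one of the following holds:

(a) $T\ge2\tau(F)$.

(b) $T\ge\tau(F)$, and $\pi_0(\cdot|x)=\nu$ does not depend on $x$ and has compact support.

Condition (b) concerns only the true parameter. The model remains unrestricted, and the estimator below does not use (b).

**Proposition 4.2.** *Grant Assumptions A and B. For $\beta\notin\{0,\beta_0,-\beta_0\}$ and $v\ne0$, both events $\{q(X)\notin V(X\beta)\}$ and $\{\dot q(X)v\notin V(X\beta_0)\}$ have positive probability.*

This is proved in Section 6.2. To estimate $\beta$ we use a total family of instruments, in the spirit of Domínguez and Lobato [10]. Let $\iota(x)=(x^{\mathbf j}/\mathbf j!)_{\mathbf j}\in\ell^2$, where $\mathbf j$ runs over all multi-indices. With the unit vectors $e_y\in\mathbb R^{2^T}$, put

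$$\Psi_\beta(x,y)=\iota(x)\otimes M(x\beta)e_y.$$

Let $\hat\mu(\beta)$ be the sample mean of $\Psi_\beta(X,Y)$, and let $\hat\zeta$ be the sample mean of $(X_1-X_2)(Y_1-Y_2)$. For a compact set $B\subseteq\mathbb R^k\setminus\{0\}$ with $\beta_0$ in its interior, choose

$$\hat\beta_n\in\operatorname{argmin}\big\{\|\hat\mu(\beta)\|:\beta\in B,\ \beta^\top\hat\zeta\ge0\big\}.$$

**Theorem 4.3.** *Under Assumptions A and B the matrix $I$ is nonsingular, and $P_{\beta,\pi}=P_0$ implies $\beta=\beta_0$. The estimator $\hat\beta_n$ is regular and asymptotically normal with rate $n^{-1/2}$.*

The proof is in Section 6.3.

### 4.2 Error distributions of abelian type

It remains to decide when $\tau(F)$ is finite.

**Definition 4.4.** A function is *of abelian type* if it has the form $f\circ\gamma$, where

- $G$ is a connected commutative complex algebraic group,
- $\gamma:\mathbb C\to G$ is a holomorphic homomorphism with Zariski dense image, and
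- $f$ is a rational function on $G$.

Such a function is meromorphic on $\mathbb C$. Linear groups give exactly the rational functions of $u,e^{\lambda_1u},\dots,e^{\lambda_ju}$ with $\lambda_i\in\mathbb C$. Other groups contribute elliptic functions, abelian functions and their degenerations. The central step is the following local statement, proved in Section 6.4.

**Proposition 4.5.** *Let $F$ be analytic near $0$. Suppose that for some $T$ the functions (2.1) are linearly dependent near $0$ for all sufficiently small $a$. Then $F$ coincides near $0$ with a function $f\circ\gamma$ of abelian type. The group can be chosen such that $\dim G\le T-1$ and the field $\{g\circ\gamma:g\in\mathbb C(G)\}$ is generated by finitely many real translates of $F$.*

**Theorem 4.6.** *An analytic distribution function $F$ satisfies $\tau(F)<\infty$ if and only if it is of abelian type.*

*Proof.* Necessity follows from Proposition 4.5 and the identity theorem.

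Conversely, let $F=f\circ\gamma$. The rational function $(g,g')\mapsto f(gg')$ on $G\times G$ is a quotient of two elements of $\mathbb C(G)\otimes\mathbb C(G)$. We pull this identity back along $(\gamma,\gamma)$, which has Zariski dense image. This gives a space $E$ of meromorphic functions, of finite dimension $e$, such that for all but countably many $s$

$$F_s=N_s/D_s\qquad\text{with }N_s,D_s\in E,\ D_s\ne0.$$

For almost all $a$, each function $\varphi_S\prod_{t\le T}D_{a_t}$ is therefore a product of $T$ elements of $E$. Such products span a space of dimension at most $\binom{T+e-1}{e-1}$, which is smaller than $2^T$ for large $T$. Lemma 2.2(i) now yields $\tau(F)\le T$. ∎

Together with Theorems 3.2 and 4.3 we arrive at our main result.

**Corollary 4.7.** *Grant Assumption A. Let $\beta_0\ne0$, and let $X$ have a bounded density which is positive on $\mathcal X^T$ for a nonempty open set $\mathcal X$.*

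*(i) If $F$ is of abelian type, there is $T_0$, depending only on $F$, such that for $T\ge T_0$ the slope is identified and has a regular $\sqrt n$-consistent estimator.*

*(ii) If $F$ is not of abelian type, then for every $T$ the information is zero and the lower bound of Theorem 3.2(iii) holds.*

For most distributions the criterion takes an elementary form. Call $F$ *non-oscillating* if every real polynomial in finitely many translates of $F$ either vanishes identically or has finitely many real zeros. This holds, for instance, for every analytic $F$ definable in an o-minimal structure.

**Corollary 4.8.** *A non-oscillating analytic distribution function has finite threshold if and only if it is a quotient of two sums $\sum_jP_j(u)e^{\lambda_ju}$ with real polynomials $P_j$ and real exponents $\lambda_j$.*

The proof is in Section 6.5.

**Example 4.9 (Logistic mixtures).** Let $F=\sum_{j=1}^dw_j\Lambda(\cdot-\mu_j)$ with $\Lambda(u)=e^u/(1+e^u)$. Each $F_s$ is a quotient of polynomials of degree at most $d$ in $z=e^u$. The count in the proof of Theorem 4.6 gives

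$$\tau(F)\le\min\{T:dT+1<2^T\}.$$

So the threshold is at most $3$ for two components, at most $5$ for six components, and at most $10$ for $102$ components.

For $d=2$, weights $w,1-w\in(0,1)$ and distinct $b_j=e^{-\mu_j}$, we have

$$\frac{F}{1-F}=z\,\frac{wb_1+(1-w)b_2+b_1b_2z}{1+(wb_2+(1-w)b_1)z}.$$

The two linear factors have different roots, since $w(1-w)(b_1-b_2)^2\neq0$. Hence neither the odds nor their reciprocal is entire in $u$, and $F$ is not generalized logistic. By Theorem 4.3, the question left open in [8] has a negative answer already for $T=3$.

**Example 4.10 (Elliptic errors).** Define $F$ by $F/(1-F)=e^u(2+\operatorname{sn}u)$, where $\operatorname{sn}$ is Jacobi's function with a modulus in $(0,1)$. The odds increase from $0$ to $\infty$ because $|\operatorname{sn}|+|\operatorname{sn}'|\le\sqrt2$. This $F$ is of abelian type. It is not a quotient of exponential polynomials, since the odds have a two-dimensional lattice of poles. Thus nonlinear groups do occur.

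**Example 4.11 (Student and Cauchy errors).** Suppose a Student distribution function were meromorphic on $\mathbb C$. Its density would then be rational with vanishing residues, so $F$ would be rational and have equal limits at $\pm\infty$. Hence $\tau(F)=\infty$ for all degrees of freedom.

## 5 Extension to smooth error distributions

The spaces $\mathcal N(a)$ make sense for every $F$. For smooth $F$, the existence of moment functions already implies analyticity.

**Theorem 5.1.** *Let $F$ be a $C^\infty$ distribution function. If for some $T$ we have $\mathcal N(a)\ne\{0\}$ for all $a$ near the origin, then $F$ is analytic and of abelian type.*

The proof is in Section 6.6. As a consequence, the identification theorem of [6] extends to any number of periods.

**Corollary 5.2.** *Let $F$ be a $C^\infty$ distribution function with bounded positive density which is not of abelian type, and let $T\ge2$. Suppose $X_t^\top\beta=\delta_t+Z_t^\top\theta$, with $\delta_1=0$, bounded $Z$ and $\beta=(\delta_2,\dots,\delta_T,\theta)$. Let $\pi_0$ satisfy A(3) for every compact interval $J$. Then there is a nonempty open set of parameters $\beta_0$ at each of which all nearby $\beta$ are observationally equivalent to $\beta_0$.*

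*Proof.* By Theorem 5.1 there is $\delta$ with $\mathcal N(\delta)=\{0\}$, and we may assume $\delta_1=0$. The functions (2.1) are then independent on some compact interval $J$, so that $\det\Gamma(\delta)>0$. For $\beta_0$ near $(\delta_2,\dots,\delta_T,0)$, the variable $\det\Gamma(X\beta_0)$ is bounded from below, and Lemma 3.1 applies. ∎

**Remark 5.3.** Some smoothness is needed in Theorem 5.1. For Laplace errors, the points $-a_t$ cut the line into at most $T+1$ intervals. On each of them the functions (2.1) are combinations of $T+1$ exponentials. Since $(T+1)^2<2^T$ for $T\ge6$, moment functions then exist for every $a$, although $F$ is not analytic.

## 6 Remaining proofs

### 6.1 Proof of Lemma 4.1

*Step 1.* We show that there is no real $s$ with $|s|\notin\{0,1\}$ such that

$$M(a)\,p(sa+\alpha)=0\qquad\text{for all }a\in\mathbb R^T,\ \alpha\in\mathbb R. \tag{6.1}$$

Suppose there is. For almost all $a$, the points $s^ja$, $j\in\mathbb Z$, all lie in $\mathcal R$. There (6.1) gives $V(s^{j+1}a)\subseteq V(s^ja)$, and equality holds because the dimensions agree. By continuity in $a$, (6.1) holds for every integer power of $s$. In particular, it holds along a sequence $s_j\to+\infty$.

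Let $m$ be a row of $M$ that does not vanish identically. Write $a=(a',\sigma)$ with $a'\in\mathbb R^{T-1}$. By Lemma 2.2(i) we can fix $a'$ such that $m(a',\cdot)\not\equiv0$ and $s_ja'\notin\mathcal D_{T-1}$ for all $j$. Expand

$$m(a',\sigma)^\top p(u)=\sum_{S\subseteq\{1,\dots,T-1\}}\big(c_S(\sigma)F(u_T)+d_S(\sigma)\big)\prod_{t\in S}F(u_t).$$

The functions $c_S,d_S$ are analytic and not all zero. Since $s_ja'\notin\mathcal D_{T-1}$, there is $\alpha_j\in[0,1]$ such that the pair of functions

$$(C_j,D_j)=\sum_S(c_S,d_S)\prod_{t\in S}F(s_ja_t+\alpha_j)$$

is nonzero. By (6.1),

$$C_j(\sigma)F(s_j\sigma+\alpha_j)+D_j(\sigma)=0\qquad\text{for all }\sigma.$$

All these pairs lie in one finite-dimensional space of analytic functions. After normalization, a subsequence converges to a nonzero pair $(C,D)$. In the limit, $D=0$ on $(-\infty,0)$ and $C+D=0$ on $(0,\infty)$. Analyticity gives $C=D=0$, a contradiction.

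*Step 2.* Suppose the first function in the lemma vanishes. If $\beta$ and $\beta_0$ are linearly independent, then $(x\beta,x\beta_0)$ ranges over $\mathbb R^T\times\mathbb R^T$, and (6.1) holds with $s=2$. Otherwise $\beta_0=s\beta$ with $|s|\notin\{0,1\}$, and (6.1) holds with this $s$. Both cases contradict Step 1.

*Step 3.* Suppose the second function vanishes. Whether or not $v$ is parallel to $\beta_0$, it follows that $M(a)\,\partial_s|_{s=1}\,p(sa+\alpha)=0$ for all $a$ and $\alpha$.

Fix $a\in\mathcal R$. Choose $\alpha_1,\dots,\alpha_r$ such that the columns of $U(s)=(p(sa+\alpha_i))_{i\le r}$ form a basis of $V(sa)$ for $s$ near $1$. The preceding identity, applied at $sa$, shows that the columns of $U'(s)$ lie in $V(sa)$. Hence $U'=UH$ with a continuous matrix function $H$.

So $M(a)U(s)$ solves a linear differential equation and vanishes at $s=1$. It therefore vanishes for $s$ near $1$, which gives $M(a)p(sa+\alpha)=0$ for these $s$ and all $\alpha$. By analyticity in $s$ and continuity in $a$, (6.1) holds for all $s$. This contradicts Step 1. ∎

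### 6.2 Proof of Proposition 4.2

Write $\tau=\tau(F)$, and let $z\in\mathbb R^{\tau\times k}$ denote a block of $\tau$ periods. For a row $m$ of the matrix $M$ belonging to $\tau$ periods, put

$$w(z)=m(z\beta)\qquad\text{or}\qquad w(z)=-\partial_t\big|_{t=0}\,m(z(\beta_0+tv))$$

for the first or the second event, respectively. In both cases let

$$g(z,\alpha)=w(z)^\top p(z\beta_0+\alpha).$$

In the second case, differentiating the identity $m(z\beta)^\top p(z\beta+\alpha)=0$ shows that

$$g(z,\alpha)=m(z\beta_0)^\top\partial_t\big|_{t=0}\,p(z(\beta_0+tv)+\alpha).$$

By Lemma 4.1 we can choose the row such that $g\not\equiv0$.

Let $z^1$ be the first block of $x$ and, under B(a), let $z^2$ be the second. Put $m^1=m(z^1\beta)$ in the first case and $m^1=m(z^1\beta_0)$ in the second. For any vector $\xi\in\mathbb R^{2^{T-\tau}}$, the tensor $m^1\otimes\xi$ is orthogonal to $V(x\beta)$ or $V(x\beta_0)$, respectively. For $\xi=\mathbf 1$ and for $\xi=w(z^2)\otimes\mathbf 1$, its scalar product with $q(x)$ or $\dot q(x)v$ equals

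$$\int g(z^1,\alpha)\,\pi_0(d\alpha|x)\qquad\text{and}\qquad\int g(z^1,\alpha)g(z^2,\alpha)\,\pi_0(d\alpha|x). \tag{6.2}$$

In the second case we have used the product rule and $(m^1)^\top p(z^1\beta_0+\alpha)=0$. It suffices to show that one of these integrals is nonzero with positive probability.

*Case B(a).* By analyticity there is $z^*\in\mathcal X^\tau$ with $\int_Jg(z^*,\alpha)^2d\alpha>0$. As $z\to z^*$, we have $g(z,\cdot)\to g(z^*,\cdot)$ uniformly on $\mathbb R$. Hence the second integral in (6.2) is at least

$$c_0\int_Jg(z^*,\alpha)^2d\alpha-o(1)\qquad\text{as }z^1,z^2\to z^*,$$

uniformly in $x$. It is thus positive on a set of positive probability.

*Case B(b).* The first integral in (6.2) is analytic in $z^1$. If it vanishes almost surely, it vanishes on all of $\mathbb R^{\tau\times k}$. Adding a vector $h\in\mathbb R^k$ to every row of $z$ leaves $w(z)$ unchanged and shifts $g(z,\cdot)$ by $h^\top\beta_0$. Therefore

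$$\int g(z,s+\alpha)\,\nu(d\alpha)=0\qquad\text{for all }z\text{ and }s.$$

This is a deconvolution equation, which we treat as in [16, Thm. 3.2]. The derivative $\partial_\alpha g(z,\cdot)$ is integrable, and the characteristic function of $\nu$ has only isolated zeros. Taking Fourier transforms gives $\partial_\alpha g=0$. The equation then forces $g\equiv0$, a contradiction. ∎

### 6.3 Proof of Theorem 4.3

Propositions 2.3 and 4.2 show that $I$ is nonsingular.

Let $\zeta=\mathbb E[(X_1-X_2)(Y_1-Y_2)]$. Since $F$ is strictly increasing, $\beta^\top\zeta>0$ for every nonzero slope $\beta$ that generates $P_0$, whereas $\beta=0$ would give $\zeta=0$. Thus $P_{\beta,\pi}=P_0$ excludes $\beta\in\{0,-\beta_0\}$. It also implies $q(X)\in V(X\beta)$ almost surely, so $\beta=\beta_0$ by Proposition 4.2.

Let $\mu(\beta)=\mathbb E[\Psi_\beta(X,Y)]$, so that $\mu(\beta_0)=0$. Polynomials are dense in $L^2$ of the law of $X$, and $X\beta\in\mathcal R$ almost surely for $\beta\ne0$. Hence $\mu(\beta)=0$ if and only if $q(X)\in V(X\beta)$ almost surely. So $\mu$ has no zero in $B\setminus\{\pm\beta_0\}$.

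Differentiating $M(x\beta)q_{\beta,\pi_0}(x)=0$ shows that the derivative $\dot\mu$ of $\mu$ at $\beta_0$ is given by

$$\dot\mu v=-\mathbb E\big[\iota(X)\otimes M(X\beta_0)\dot q(X)v\big].$$

It is injective by Proposition 4.2.

The function $\Psi_\beta$ and its first two derivatives in $\beta$ are bounded. Thus $\hat\mu$ and its derivative converge uniformly on $B$ in probability. With probability tending to one, the constraint $\beta^\top\hat\zeta\ge0$ admits a fixed neighbourhood of $\beta_0$ and excludes one of $-\beta_0$. Consequently $\hat\beta_n$ is consistent. The first order condition and a Taylor expansion give

$$\sqrt n(\hat\beta_n-\beta_0)=-(\dot\mu^\star\dot\mu)^{-1}\dot\mu^\star\sqrt n\,\hat\mu(\beta_0)+o_P(1).$$

This proves asymptotic normality with the bounded influence function $\psi=-(\dot\mu^\star\dot\mu)^{-1}\dot\mu^\star\Psi_{\beta_0}$. Its coordinates $\psi_j$ take values in $\mathcal N(x\beta_0)$, and the formula for $\dot\mu$ shows that $A^\star\psi_j$ is the gradient of $\beta_j$. Regularity follows from Le Cam's third lemma. ∎

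### 6.4 Proof of Proposition 4.5

We use Weil's theorem in the following form, see [18] and [4, Ch. 5].

> Let $W$ be an irreducible complex variety with a rational map $*:W\times W\dashrightarrow W$. Suppose that $*$ is associative as a rational map, and that $(v,w)\mapsto(v,v*w)$ and $(v,w)\mapsto(v*w,w)$ are birational. Then $W$ is birational to a connected algebraic group, in such a way that $*$ becomes the multiplication.

In this subsection $x,y,z$ are complex variables, and functions are regarded as meromorphic germs at the origin. We may assume that $F$ is not constant and is holomorphic on $\{|x|<3\epsilon\}$.

*Step 1: the field of translates.* For $a\in(-\epsilon,\epsilon)^T$, dependence of the germs (2.1) means that their Gram determinant on $[-\epsilon,\epsilon]$ vanishes. This determinant is analytic in $a$, so dependence holds on the whole cube. Take $T$ minimal with this property; then $T\ge2$.

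Fix $(a_1,\dots,a_{T-1})\in(-\epsilon,\epsilon)^{T-1}$ such that the products $\varphi_S$, $S\subseteq\{1,\dots,T-1\}$, are independent. Put

$$K=\mathbb C(F_{a_1},\dots,F_{a_{T-1}}).$$

For real $|s|<\epsilon$ there is a nontrivial relation $F_s\sum_Sc_S\varphi_S=\sum_Sd_S\varphi_S$. By independence, $\sum_Sc_S\varphi_S\ne0$. Hence $F_s\in K$ for all such $s$, including $s=0$.

*Step 2: a linear algebra fact.* Let $\xi_1,\dots,\xi_N$ be holomorphic near $(0,0)$. Assume that the functions $\xi_i(x,\cdot)$ are linearly dependent for each small real $x$, and that $\xi_i(\cdot,y)\in K$ for each small real $y$. We claim that

$$\sum_ic_i(x)\,\xi_i(x,y)=0\qquad\text{for some }c_1,\dots,c_N\in K,\text{ not all zero}. \tag{6.3}$$

Indeed, each determinant $\det(\xi_i(\cdot,y_j))_{i,j}$ vanishes at all small real $x$, so it is zero in $K$. The vectors $(\xi_i(\cdot,y))_i$ therefore span a proper subspace of $K^N$. Any nonzero linear form annihilating this subspace gives (6.3), first for real $y$ and then by the identity theorem.

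*Step 3: the addition law.* Let $K_x$, $K_y$ and $K_{x+y}$ be the copies of $K$ in the variables $x$, $y$ and $x+y$. Functions of $y$ that are independent over $\mathbb C$ remain independent over $K_x$, as one sees by freezing $x$. The same holds for functions of $x+y$. In particular, the compositum $K_xK_y$ is the fraction field of $K\otimes_{\mathbb C}K$.

Fix $t\le T-1$ and apply Step 2 to the functions

$$\varphi_S(y)\qquad\text{and}\qquad\varphi_S(y)F_{a_t}(x+y).$$

For fixed $x$ these are the products (2.1) for the shifts $(a_1,\dots,a_{T-1},a_t+x)$, so they are dependent. For fixed $y$ they lie in $K$ by Step 1. In the resulting relation (6.3) the coefficient of $F_{a_t}(x+y)$ is nonzero, because the $\varphi_S(y)$ are independent over $K_x$. Hence $K_{x+y}\subseteq K_xK_y$.

Next apply Step 2 to the functions

$$\varphi_S(x+y)\qquad\text{and}\qquad\varphi_S(x+y)F_{a_t}(y).$$

For fixed $x$ they belong to the shifts $(a_1+x,\dots,a_{T-1}+x,a_t)$, and for fixed $y$ they lie in $K$. The same argument gives $K_y\subseteq K_xK_{x+y}$. By symmetry in $x$ and $y$,

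$$K_xK_y=K_xK_{x+y}=K_yK_{x+y}. \tag{6.4}$$

*Step 4: the group.* Let $W$ be a variety with function field $K$. The embedding $K\to K_xK_y$, $g\mapsto g(x+y)$, defines a dominant rational map $*:W\times W\dashrightarrow W$. This map is commutative. It is associative, because both bracketings pull $g$ back to $g(x+y+z)$. The two birationality conditions are exactly (6.4).

By Weil's theorem, $K=\mathbb C(G)$ for a connected commutative algebraic group $G$ whose multiplication pulls $g$ back to $g(x+y)$. Moreover $\dim G=\operatorname{trdeg}K\le T-1$.

*Step 5: the one-parameter subgroup.* Take an affine open set $U\subseteq G$ and generators $g_1,\dots,g_l\in K$ of its coordinate ring. Then $\gamma=(g_1,\dots,g_l)$ maps a small punctured disc holomorphically into $U$. Each rational function on $G$ pulls back under $\gamma$ to the corresponding element of $K$. So $\gamma$ has Zariski dense image, and so has $(\gamma(x),\gamma(y))$ in $G\times G$.

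For $(x,y)$ in a dense open set we thus have $\gamma(x)\gamma(y)\in U$ and $g_i(\gamma(x)\gamma(y))=g_i(x+y)$ for all $i$. By continuity,

$$\gamma(x)\gamma(y)=\gamma(x+y)$$

whenever $x$, $y$ and $x+y$ are small and nonzero. The formula $\gamma(x)=\gamma(x+y_0)\gamma(y_0)^{-1}$ extends $\gamma$ holomorphically to $x=0$.

So $\gamma$ is a local homomorphism. It is therefore the germ of a one-parameter subgroup $\mathbb C\to G$. Finally, $F\in K$ corresponds to some $f\in\mathbb C(G)$, and $F=f\circ\gamma$. ∎

### 6.5 Proof of Corollary 4.8

A quotient of the stated form is of abelian type. One takes for $G$ the Zariski closure of $u\mapsto(u,e^{\lambda_1u},\dots,e^{\lambda_ju})$ in $\mathbb C\times(\mathbb C^*)^j$.

Conversely, let $\tau(F)<\infty$, and take $G$, $\gamma$ and $K$ from Proposition 4.5. The field $K$ is generated by real translates of $F$, so it is closed under complex conjugation on $\mathbb R$. If $g\in K$ is real, then $g-c$ has eventually constant sign for each $c\in\mathbb R$, because $F$ is non-oscillating. Hence every element of $K$ converges in $\mathbb C\cup\{\infty\}$ as $u\to+\infty$.

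By the Barsotti–Chevalley theorem [12], $G$ is an extension of an abelian variety by a group $\mathbb C^i\times(\mathbb C^*)^j$. Suppose the abelian variety is nontrivial, and let $g$ be a nonconstant rational function on it. By compactness, the image of $\gamma(u)$ in the abelian variety returns arbitrarily close to the identity at arbitrarily large real times. Then $g(\gamma(u_0))$ is a limit point of $g\circ\gamma$ at $+\infty$ for every real $u_0$ at which $g$ is regular. This contradicts the convergence of the nonconstant function $g\circ\gamma$.

Thus $G$ is linear, and $K$ is generated by exponentials $e^{\lambda u}$ and possibly $u$. With $e^{\lambda u}$, the field also contains $e^{(\lambda-\bar\lambda)u}$, which converges only if $\lambda$ is real. Since $F$ is real, the coefficients of the quotient can be taken real as well. ∎

### 6.6 Proof of Theorem 5.1

For a polynomial $P$ write $P[F]=P(F,F',F'',\dots)$.

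*Step 1.* For small $h>0$, a relation at $a=(0,h,\dots,(T-1)h)$ is a nonzero polynomial of degree at most $T$ in $F,F_h,\dots,F_{(T-1)h}$. By an invertible linear substitution it becomes a nonzero polynomial of degree at most $T$ in the difference quotients of $F$ of orders $0,\dots,T-1$. Normalize its coefficients and let $h\to0$ along a subsequence. We obtain a polynomial $P\ne0$ with $P[F]=0$ on $\mathbb R$.

*Step 2.* Let $Z$ be the closed set of points at which $F$ is not analytic. By Proposition 4.5, on each component of $\mathbb R\setminus Z$ the function $F$ agrees with a meromorphic function on $\mathbb C$. Since $F$ is bounded, this function is holomorphic at the finite endpoints of the component. At an isolated point of $Z$, the two adjacent functions would have the same Taylor series and hence coincide. So $Z$ has no isolated points.

*Step 3.* We adapt the perfect set argument of Corominas and Sunyer Balaguer [7]. Suppose $Z\ne\emptyset$. Consider pairs $(P,U)$, where $U$ is an open interval meeting $Z$ and $P\ne0$ satisfies $P[F]=0$ on $Z\cap U$. Such pairs exist by Step 1. Choose one for which $P$ has minimal total degree.

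Let $r$ be the highest order of derivative occurring in $P$, and let $P_r$ be the partial derivative of $P$ in the corresponding variable. By minimality, $P_r[F](z)\ne0$ for some $z\in Z\cap U$.

The smooth function $P[F]$ vanishes on $Z\cap U$, which has no isolated points. Hence all its derivatives vanish there too. Each component of $U\setminus Z$ has an endpoint in $Z\cap U$, and by Step 2 the restriction of $P[F]$ to the component extends analytically across this endpoint. Thus $P[F]=0$ on all of $U$.

By the implicit function theorem, $F$ solves an equation $F^{(r)}=H(F,\dots,F^{(r-1)})$ with analytic $H$ near $z$. For $r=0$ this means that $F$ is locally constant. In either case $F$ is analytic at $z$, a contradiction. Therefore $Z=\emptyset$, and Proposition 4.5 completes the proof. ∎
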